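\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}
\title{Vacuum Formation for Isentropic Flow in Three Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a vacuum can form in finite time in the three-dimensional isentropic Euler equations, for every adiabatic exponent $\gamma>1$. The initial data are spherically symmetric and arbitrarily close in $C^1$ to a constant state at rest. The solution is bounded, piecewise $C^1$ and entropy admissible, and its Mach number is uniformly small. The density at the centre is lowered infinitely many times by focusing rarefaction waves, each of which is emitted by an outgoing shock. The sum of all shock strengths is arbitrarily small.
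\end{abstract}
\maketitle

\section{Introduction}
We ask whether the density of a polytropic gas can reach zero in finite time if it is initially bounded away from zero. The equations lose strict hyperbolicity at the vacuum, so this is a basic question for the theory of solutions with shocks. For the general background we refer to Dafermos \cite{Da}.\medskip

The isentropic Euler equations in three space dimensions read
\begin{equation}\label{euler}
\begin{cases}
\partial_t\rho+\operatorname{div}(\rho\mathbf u)=0,\\
\partial_t(\rho\mathbf u)+\operatorname{div}(\rho\mathbf u\otimes\mathbf u)+\nabla p=0,
\end{cases}
\qquad p=\rho^\gamma/\gamma,\quad\gamma>1,
\end{equation}
with density $\rho$ and velocity $\mathbf u$. Weak solutions are required to satisfy
\begin{equation}\label{energy}
\partial_t\mathcal E+\operatorname{div}((\mathcal E+p)\mathbf u)\le0,\qquad \mathcal E=\tfrac12\rho|\mathbf u|^2+\tfrac{p}{\gamma-1}.
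\end{equation}

\subsection{Previous results}
In one dimension, a large jump in the initial velocity opens a vacuum at once; see Liu and Smoller \cite{LS}. For classical solutions, Chen, Pan and Zhu \cite{CPZ} and Chen \cite{Ch} proved time-dependent lower bounds on the density; see also \cite{CCZ}. These bounds rest on the Riccati equations of Lax \cite{La} and do not extend across shocks. Bressan, Chen and Zhang \cite{BCZ} showed with approximate solutions how repeated shock interactions obstruct a priori estimates. For radial flow, Cai, Chen and Wang \cite{CCW} obtained a lower bound for smooth supersonic expanding waves. The finite energy solutions of \cite{CP,Sc} include the origin, but that theory does not decide whether a vacuum appears.\medskip

The known examples with a vacuum forming at the centre are self-similar and of large amplitude. In the non-isentropic system, a point vacuum remains after the collapse of a Guderley shock \cite{JT,JLS}, at which the solution is unbounded. The closest earlier work is by Jenssen and Johnson \cite{JJ}. They found continuous isentropic flows in three dimensions whose density vanishes at the centre at the time of collapse. Their construction needs a sufficiently large $\gamma>3$ and is partly numerical. See \cite[Remark 1.1]{Je} for a comparison of these flows. We know of no example for \eqref{euler} with $1<\gamma\le3$, and of none with small data for any $\gamma$.

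\subsection{A vacuum produced by weak shocks}
We work in the following class. Here $r=|x|$ and $\mathbf u=u\,x/r$.
\begin{definition}\label{def}
A bounded radial pair $(\rho,\mathbf u)$ on $[0,T]\times\mathbb R^3$ is a piecewise classical entropy solution if:
\begin{itemize}
\item[PC0:] It satisfies \eqref{euler} and \eqref{energy} in the sense of distributions.
\item[PC1:] For $r>0$ we have $\rho>0$, and $(\rho,u)$ is $C^1$ up to both sides of a locally finite family of disjoint $C^1$ curves $t=S(r)$.
\item[PC2:] Each curve is an outgoing Lax shock: the Rankine--Hugoniot conditions hold, and the density is larger on the later side.
\end{itemize}
\end{definition}
For every $\gamma>1$ we construct such a solution with $\rho(t,x)\to0$ as $(t,x)\to(T,0)$; see Theorem \ref{main}. Its initial data are arbitrarily close to $(1,0)$ in $C^1$, and equal to $(1,0)$ outside a spherical shell. Thus no smallness of the data in $C^1$, of the Mach number or of the shocks gives a lower bound on the density. We claim no regularity of the data beyond $C^1$, and we do not prove uniqueness.\medskip

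We prescribe a state at rest at the centre and solve the equations with $r$ as the evolution variable. Exchanging time and space is a standard device in boundary control \cite{LRJ}. We also use three classical facts. Spherical waves steepen on a logarithmic scale \cite{Jo}. A shock that absorbs a compression emits a rarefaction of the other family \cite{CF}. A constant radial inflow produces a self-similar shock with a quiescent core \cite{CL}, which is exponentially weak for small speeds, as in the piston problem \cite{Li}. The new point is that these effects combine into a step which lowers the density and can be repeated indefinitely.

\subsection{Organization of the paper}
Section \ref{s2} contains the radial equations and the basic estimates. Section \ref{s3} explains the mechanism. The self-similar flow is studied in Section \ref{s4}. In Section \ref{s5} we lower the density once, and in Section \ref{s6} we iterate. Section \ref{s7} concludes.

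\section{The radial equations and basic definitions}\label{s2}
\subsection{Riemann invariants, characteristics and shocks}
All states will be subsonic. We set
\begin{gather*}
\theta=\tfrac{\gamma-1}2,\quad \kappa=\tfrac{\gamma+1}4,\quad c=\rho^\theta,\quad a=\tfrac c\theta-u,\quad b=\tfrac c\theta+u,\quad U=(a,b),\\
\mu_\pm=\frac1{c\pm u},\qquad m=\mu_++\mu_-,\qquad L_\pm=r(\partial_r\pm\mu_\pm\partial_t).
\end{gather*}
The state at rest with $\rho=1$ is denoted by $U_*$. Away from shocks, \eqref{euler} becomes
\begin{equation}\label{sys}
\begin{aligned}
L_-a&=F^-:=c\mu_-(b-a)=b-a+2\mu_-u^2,\\
L_+b&=F^+:=c\mu_+(a-b)=a-b+2\mu_+u^2.
\end{aligned}
\end{equation}
The operators $L_-$ and $L_+$ differentiate with respect to $\log r$ along incoming and outgoing characteristics. The \emph{label} $\zeta$ of a characteristic is its time at $r=0$. We have $\partial_a\mu_-=-\kappa\mu_-^2$ and $\partial_b\mu_+=-\kappa\mu_+^2$. The equations and the shock conditions are invariant under
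\begin{equation}\label{scale}
U\mapsto kU\big(k(t-t_0)/\lambda,\;r/\lambda\big),\qquad k,\lambda>0.
\end{equation}

A \emph{flow} is a subsonic solution on a region of the $(t,r)$-plane which satisfies PC1 and PC2 with finitely many shocks. The earlier side of a shock is said to be \emph{ahead} of it, and the later side \emph{behind} it. As $r$ increases, outgoing characteristics enter the shock from both sides, and incoming characteristics cross it from behind. In particular, the flow behind a shock does not depend on the flow ahead of it.

Flows converge in the \emph{piecewise $C^1$ sense} if the shock curves converge in $C^1$ and the pieces between them have extensions which converge in $C^1$. We recall the classical local theory for diagonal systems with free boundaries.

\begin{proposition}[see \cite{LY}]\label{local}
Let subsonic, piecewise $C^1$ data be given on $r=r_0>0$, constant for large $|t|$. Assume that they have finitely many jumps, each an outgoing Lax shock satisfying the first order compatibility condition. Then they determine a unique flow for $r\ge r_0$ close to $r_0$, with domains of dependence bounded by characteristics.

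The flow continues as long as $U$ stays in a compact subsonic set, $U_t$ is bounded, and the strengths and mutual distances of the shocks are bounded below. On compact intervals of existence it depends continuously on the data in the piecewise $C^1$ sense.

Without shocks, the same holds on $t\le t_1$ if $C^1$-compatible values of $a$ are prescribed on $t=t_1$.
\end{proposition}

Traces of flows are automatically compatible. The continuous dependence follows from the Arzel\`a--Ascoli theorem, since the iteration in \cite{LY} controls both the uniform distance of two solutions and the modulus of continuity of their derivatives. The once differentiated equations hold along characteristics.

We use two consequences of \eqref{sys} in regions without shocks.
\begin{itemize}
\item[(MP)] The values of $a$ and $b$ stay in any interval which contains their values where the characteristics enter the region. Indeed, $F^-$ has the sign of $b-a$ and $F^+$ has the opposite sign.
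\item[(MO)] Near $U_*$, the inequalities $a_t,b_t\ge0$ propagate. Indeed, $a_t$ and $b_t$ solve a linear system with off-diagonal coefficients $F^-_b>0$ and $F^+_a>0$.
\end{itemize}

Until Section \ref{s6}, all states lie in a small fixed neighbourhood of $U_*$, in which $\mu_\pm\in[0.99,1.01]$. Constants $C$ depend only on $\gamma$ and on fixed cut-off functions, and $A\asymp B$ means $B/C\le A\le CB$.

\begin{lemma}\label{riccati}
There are smooth functions $\phi>0$ and $\psi$ near $U_*$ which satisfy $\phi=\kappa/c^2$, $\psi=\kappa\log\rho$ and $\psi_a=\psi_b=\kappa/(2c)$ on states at rest, and for which
\[
X=\phi(a,b)\,ra_t,\quad Y=\phi(b,a)\,rb_t,\quad\Pi=X+\psi(a,b),\quad\Sigma=Y-\psi(b,a)
\]
satisfy
\begin{equation}\label{ric}
\begin{aligned}
L_-\Pi&=-X^2+u(\alpha_2X^2+\alpha_1X+\alpha_0u),\\
L_+\Sigma&=Y^2+u(\tilde\alpha_2Y^2+\tilde\alpha_1Y+\tilde\alpha_0u),
\end{aligned}
\end{equation}
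with smooth functions $\alpha_i,\tilde\alpha_i$ of $U$. In particular,
\begin{equation}\label{ric2}
\begin{aligned}
-C(X^2+u^2)&\le L_-\Pi\le-\tfrac12X^2+Cu^2,\\
\tfrac12Y^2-Cu^2&\le L_+\Sigma\le C(Y^2+u^2).
\end{aligned}
\end{equation}
\end{lemma}
\begin{proof}
With $P=ra_t$ and $Q=rb_t$ we have $L_-b=F^+-mQ$ and
\[
L_-P=(1+F^-_a)P+F^-_bQ+(\partial_a\mu_-)P^2+(\partial_b\mu_-)PQ.
\]
Define $\phi$ and $\psi$ by $m\phi_b=\phi\,\partial_b\mu_-$ and $m\psi_b=\phi F^-_b$, with the stated values on $a=b$. There $\psi_b=\kappa/(2c)$ and $\psi_a+\psi_b=\kappa/c$. All terms containing $Q$ cancel, and
\[
L_-\Pi=\phi(\partial_a\mu_-)P^2+\big[\phi(1+F^-_a)+\phi_aF^-+\phi_bF^+\big]P+2uc(\psi_a\mu_--\psi_b\mu_+).
\]
On $u=0$ we have $\partial_a\mu_-=-\phi$, and both the square bracket and the last parenthesis vanish. This gives the first equation. The second follows from the symmetry $t\mapsto-t$, $a\leftrightarrow b$.
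\end{proof}

At a shock, the index $0$ marks the side ahead and $1$ the side behind. The strength is $s=b_1-b_0>0$. The standard expansion of the Rankine--Hugoniot conditions \cite{CF,Da} gives
\begin{equation}\label{rh}
a_0=a_1+s^3\Gamma(U_1,s),\qquad S'=\tfrac12\big(\mu_+(U_0)+\mu_+(U_1)\big)+O(s^2),
\end{equation}
where $\Gamma$ is smooth and positive.

\begin{lemma}\label{shock}
Let $1\le r\le3$, and assume $|U-U_*|+|X_1|+|Y_1|\le C\delta$ with $\delta$ small.
\begin{enumerate}[label=(\roman*)]
\item We have $|s'|\le Cs(1+|Y_0|)$ and $\Pi_0-\Pi_1=\Theta s^3Y_0+O(s)$, where $\Theta\asymp1$.
\item Consider an outgoing characteristic at time distance $d(r)$ ahead of the shock, and put $W=b_1-b$ on it. Assume $|X|\le C\delta$ and $Y\ge-C\delta$ between it and the shock. Then $W\ge s-C\delta d$ and, up to errors $O(\delta)(|W|+d)$,
\begin{equation}\label{dW}
a=a_1,\qquad -d'=\mu_+-S'=\kappa(W-s/2),\qquad rW'=-W.
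\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
Along the shock, for $i=0,1$,
\[
ra_i'=F^-(U_i)+(S'+\mu_-(U_i))P_i,\qquad rb_i'=F^+(U_i)+(S'-\mu_+(U_i))Q_i.
\]
By \eqref{rh}, $S'-\mu_+(U_i)=\mp(\kappa/2+O(\delta))s$, with the upper sign for $i=0$. Hence $rs'=(\frac12+O(\delta))sY_0+O(s)$. Differentiating the first relation in \eqref{rh} now gives (i).

For (ii), integrate the bounds on $X$ and $Y$ in time. This yields $W\ge s-C\delta d$ and $a-a_1=O(s^3+\delta d)$. Then expand $\mu_+$ and $F^+$ around $U_1$, and use the formula for $b_1'$.
\end{proof}

\subsection{The problem with data at the centre}
A flow has \emph{centre values} $g$ if $u=0$ and $\kappa\log\rho=g(t)$ on $r=0$.

\begin{lemma}\label{axis}
Let $g$ be smooth and small, with $g'$ compactly supported and $\epsilon=\|g'\|_{C^1}$ small. Then there is a unique Lipschitz flow on $0\le r\le1$ with centre values $g$. It satisfies (MP) and (MO), has the domains of dependence given by the characteristics, and depends continuously on $g$. Moreover, $|U_t|+|U_{tt}|+|u|/r\le C\epsilon$, and
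\[
\Pi=g(\zeta)+O(\epsilon^2),\qquad\Sigma=-g(\zeta)+O(\epsilon^2)
\]
on incoming and outgoing characteristics with label $\zeta$, respectively.
\end{lemma}
\begin{proof}
Impose the data on $r=\varrho>0$ instead. Let $N_j(r)$ be the supremum of $|\partial_t^ja|$ and $|\partial_t^jb|$ up to radius $r$. From $(r^2\rho u)_r=-r^2\rho_t$ we get
\[
|u|\le CrN_1,\qquad|u_t|\le Cr(N_2+N_1^2).
\]
Divide \eqref{sys} by $r$ and differentiate in $t$. The terms $\pm\partial_t^j(b-a)/r$ cannot increase $N_j$. The other terms give
\[
N_1'\le CN_1^2,\qquad N_2'\le CN_1(N_2+N_1^2).
\]
Thus $N_1+N_2\le C\epsilon$ on $[\varrho,1]$, and we can let $\varrho\to0$.

The same argument applies to the difference of two Lipschitz solutions, because $u/r$ is bounded. This gives uniqueness, the domain of dependence and continuous dependence. The latter holds in $C^1$ for $r>0$ by the bound on $N_2$. Finally, integrate \eqref{ric2}, using $|X|+|Y|+|u|\le C\epsilon r$.
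\end{proof}

Fix $\chi\in C_c^\infty(-1,1)$ with $0\le\chi\le1$ and $\chi=1$ near $0$.

\begin{lemma}\label{pulse}
There is $\nu\in(0,1)$ with the following property. Let $g=g_0-\beta\chi((t-t_0)/\ell)$ with $\beta\ge0$ and $0<\ell\le1$, where $g_0$ and $\beta\log(2/\ell)$ are small. Let $\bar U=(h,h)$ be the state at rest given by $g_0$. Then the flow exists without shocks for $r\le1$, and
\begin{gather*}
|U-\bar U|\le C\beta(1+r/\ell)^{-\nu},\qquad|X|+|Y|\le C\beta,\\
\Pi=g(\zeta)+O(\beta^2\log(2/\ell)),\qquad\Sigma=-g(\zeta)+O(\beta^2\log(2/\ell)).
\end{gather*}
\end{lemma}
\begin{proof}
For $r\le\ell$ we rescale Lemma \ref{axis}. For larger $r$, (MP) gives $|U-\bar U|\le C\beta$. Then \eqref{ric2} and a continuity argument give existence and the bounds on $X,Y,\Pi,\Sigma$.

For the decay, rescale to $\ell=1$ and $t_0=0$. The function
\[
M(r)=\sup_t\max(|a-h|,|b-h|)
\]
is non-increasing, and $U=\bar U$ for $|t|\ge1+1.01r$. Let $r\ge12$ and $t\ge-r/2$. At radius $r/5$, the incoming characteristic through $(t,r)$ lies in this constant region. Since $c\mu_-\le2$, equation \eqref{sys} gives $|a-h|\le\frac{24}{25}M(r/5)$ at $(t,r)$.

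Now let $r\ge20$ and $t\ge0$. Between the radii $0.7r$ and $r$, the outgoing characteristic through $(t,r)$ stays in the region just considered. Since $c\mu_+\ge1/2$, we get $|b-h|\le qM(r/10)$ with a fixed $q\in[\frac{24}{25},1)$. The case $t\le0$ is symmetric. Hence $M(r)\le qM(r/10)$ for $r\ge20$.
\end{proof}

\section{Motivation and formal argument}\label{s3}
This section is not used in the proofs. By Lemma \ref{pulse}, a short dip of the density at the centre comes from an incoming wave with $X<0$, that is, from a rarefaction. Formally $L_-X=-X^2$. So a dip of depth $\beta$ and duration $\ell$ can be traced back only to a radius of about $\ell e^{1/\beta}$, where $X$ blows up. This prevents us from simply placing ever shorter dips inside one another.

Lemma \ref{shock}(i) shows a way around this obstacle. If the incoming characteristic crosses a shock at a moment when $s^3Y_0$ is larger than $C\beta$, then $X$ becomes positive. From there on the wave is a compression and can be traced back to any radius. In physical time, the shock absorbs a very steep compression and emits the rarefaction.

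We therefore need a shock and a steep outgoing wave. An upward jump of the centre values, of size $\delta$, creates a shock of strength $e^{-O(1/\delta)}$. A small dip just before the jump creates the steep wave. The jump can be undone at a cost $O(\delta^2)$ in $\Pi$. The emitted rarefaction is exponentially small, but focusing turns it into a dip of depth $\delta^{4/3}\gg\delta^2$.

\section{A self-similar flow}\label{s4}
From now on, $\delta>0$ is sufficiently small and $\eta=\delta^{4/3}$.

\begin{lemma}\label{self}
There is a flow $V=V(t/r)$ with one shock $t=x_sr$, where $x_s=1+O(\delta)$. It is at rest with $\kappa\log\rho=\eta$ for $t/r\le x_f$, where $x_f=-1+O(\delta)$. Behind the shock it is at rest with $\kappa\log\rho=g_+\in[\eta,C\delta]$. Furthermore:
\begin{enumerate}[label=(\roman*)]
\item $|V-U_*|\le C\delta$, $0\le X\le C\delta$, $0\le Y\le2+C\delta$ and $\Pi\ge\eta$. For $t/r\le0.95$ we have $Y\le C\delta$.
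\item The strength $s_*$ of the shock satisfies $\log(1/s_*)\asymp1/\delta$.
\item Suppose that an outgoing characteristic is ahead of the shock at $r=1$, at a distance $d\le Cs_*$. Then its label $\zeta<0$ satisfies $\log(1/|\zeta|)\asymp1/\delta$, and along it
\[
\int_0^1Y\,\frac{dr}r\ge\log\frac1\delta-C.
\]
\item At points of $r=1$ ahead of the shock with $Y\ge1$, we have $W\ge s_*$ and $2d\le\kappa W(2/Y-1+C\delta)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $x=t/r$, $w=-u$, $y=x+\mu_-$ and $z=\mu_+-x$. Then $L_-x=-y$, $L_+x=z$, and \eqref{sys} reads
\[
a'=\frac{2c\mu_-w}y,\qquad b'=\frac{2c\mu_+w}z,\qquad\text{so that}\qquad w'=-\frac{cmx}{yz}\,w.
\]
We start at $x=0$ with $w=\delta$ and $\rho=1+O(\delta)$. The functions $a$ and $b$ increase with $x$.

\textit{Step 1:} For $x\ge0$ we use the parameter $\sigma\ge0$ with $dx/d\sigma=z$, which is $\log r$ along an outgoing characteristic. We continue the solution as long as $Y\le3$, which keeps $z\ge w/C>0$. Here $y\asymp1$, and $x\ge1/2$ for $\sigma\ge2$. Hence
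\[
\delta e^{-C\sigma}\le w\le C\delta e^{-\sigma/C}.
\]
As $L_+V=O(w)$, we get $V-U_*=O(\delta)$, $X=O(w)$ and $Y=(2\kappa+O(\delta))w/z$. By \eqref{ric}, $L_+Y=Y^2+O(w)$, that is,
\begin{equation}\label{logY}
L_+\log Y=Y+O(z),\qquad\int z\,d\sigma\le2.
\end{equation}
After multiplication by an integrating factor $\asymp1$, this becomes $L_+\tilde Y\asymp\tilde Y^2$. Since $Y\asymp\delta$ at $\sigma=0$, the function $Y$ reaches $3$, and $\sigma\asymp1/\delta$ wherever $Y\asymp1$.

By \eqref{rh}, each $V(x)$ is the state ahead of a unique weak shock with a state at rest behind it. This shock has $s=2w+O(w^3)$, and its slope satisfies
\[
S'-x=z-(\kappa+O(\delta))w=z\big(1-(\tfrac12+O(\delta))Y\big).
\]
We place the shock at the first zero $x_s$ of this expression. This gives (ii) and the bounds on $X$ and $Y$ for $x\ge0$.

\textit{Step 2:} For $x\le0$ we use $dx/d\sigma=-y$ and continue as long as $X\le1$. As before, $w\le C\delta e^{-\sigma/C}$ and $L_-V=O(w)$. From \eqref{ric2} and $X>0$ we get $X\le C\delta$, so the solution exists for all $\sigma$.

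Thus $V$ converges to a state at rest. Since $\int y\,d\sigma<\infty$, we have $y\to0$, and $x$ converges to some $x_f=-1+O(\delta)$. By \eqref{ric2} again, $\Pi$ converges and $\int X^2d\sigma<\infty$. Hence $X\to0$. Also $Y=O(w)\to0$, so the constant extension beyond $x_f$ is $C^1$.

By \eqref{scale} we can choose the density at $x=0$ such that this constant state has $\kappa\log\rho=\eta$. The monotonicity of $a$, $b$ and $\psi$ gives $g_+\ge\eta$ and $\Pi\ge\eta$.

\textit{Step 3:} On $r=1$ we have $z=d+\mu_+-S'$ and $s_*\le W\le s_*+Cd$. By \eqref{dW}, up to errors $O(\delta)(W+d)$,
\[
z=d+\kappa(W-s_*/2),\qquad2w=W.
\]
Together with $Y=(2\kappa+O(\delta))w/z$, this proves (iv). If $d\le Cs_*$, it gives $Y\asymp1$ and hence $\sigma\asymp1/\delta$. The characteristic crosses $t=0$ at the radius $e^{-\sigma}\asymp|\zeta|$. Integrating \eqref{logY} completes (iii).
\end{proof}

\section{Lowering the density at the centre}\label{s5}
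We fix
\[
K=\delta s_*^{-3},\qquad\ell_1=\exp(-\delta^{-11/10}),\qquad\ell_2=\exp(-\delta^{-6/5}).
\]
A quantity is called \emph{negligible} if it is bounded by $e^{C/\delta}\ell_1^{\nu/2}$. It is then smaller than any fixed power of $s_*$, and it stays negligible when multiplied by a fixed power of $K$. Likewise, $\ell_2$ is smaller than any fixed power of $\ell_1$.

Let $g^0$ vanish for $t\le-4$, increase to $\eta$ on $[-4,-3]$, and equal $\eta$ on $[-3,0)$. Let it equal $g_+$ on $(0,2.05]$, decrease to $\eta$ on $[2.05,2.15]$, and equal $\eta$ afterwards. Both transitions are multiples of fixed smooth monotone profiles. Our centre values are
\begin{equation}\label{g}
g(t)=g^0(t)-\beta_1\chi\Big(\frac{t+\tau}{\ell_1}\Big)-\beta_2\chi\Big(\frac{t-t_*}{\ell_2}\Big),
\end{equation}
where $0\le\beta_1\le\delta^{3/2}$, $\beta_2\in\{0,2\eta\}$, $|t_*-2.2|\le0.01$, and $\tau>0$ is small. Lemma \ref{pulse} applies to both pulses. The jump at $t=0$ is resolved by $V$.

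For $r\le1$, the following three parts of $g$ influence disjoint regions:
\begin{itemize}
\item the initial rise, which is covered by Lemma \ref{axis};
\item the first pulse together with the jump;
\item the decrease together with the second pulse.
\end{itemize}
We treat the third part first. It determines the flow behind the shock.

\begin{lemma}\label{behind}
The flow with centre values $g_+$ for $t\le0$ and $g$ for $t>0$ exists without shocks for $r\le2.4$. It satisfies $|U-U_*|+|X|+|Y|\le C\delta$, and $\Pi=g(\zeta)+o(\eta)$ for $\zeta>0$.
\end{lemma}
\begin{proof}
For $r\le0.01$ the decrease and the pulse do not interact. Lemmas \ref{axis} and \ref{pulse} give the claim there, with errors $O(\delta^2)+O(\eta^2\log(2/\ell_2))=o(\eta)$ in $\Pi$. On $[0.01,2.4]$, (MP) and \eqref{ric2} show that $\Pi$ and $\Sigma$ change by $O(\delta^2)$.
\end{proof}

Next we consider the second part. The outgoing characteristics with $|\zeta+\tau|\le\sqrt{\ell_1}$ form the \emph{strip}. We assume:
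\begin{itemize}
\item[(A)] At $r=1$, the outgoing characteristic of $V$ with label $-\tau+\sqrt{\ell_1}$ is ahead of the shock, at a distance at most $Cs_*$.
\end{itemize}
Then $\log(1/\tau)\asymp1/\delta$ by Lemma \ref{self}(iii). We compare the flow with $V$ along characteristics with the same label.

\begin{lemma}\label{first}
Assume (A). The flow generated by the first pulse and the jump continues as long as $r\le1$ and $Y\le K$. It equals $V$ on the later side of the strip. Moreover:
\begin{enumerate}[label=(\roman*)]
\item $|U-U_*|+|X|\le C\delta$, $Y\ge-C\delta$ and $\Pi\ge\eta-o(\eta)$.
\item On outgoing characteristics outside the strip, the position, $U$ and $Y$ differ from those of $V$ by negligible amounts.
\item The time width of the strip is at most $\ell_1^{1/3}$.
\item If $\beta_1=\delta^{3/2}$ and $r=1$ is reached, then $Y\ge\delta^{-1/2}/C$ at $r=1$ on the outgoing characteristic with label $-\tau$.
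\end{enumerate}
\end{lemma}
\begin{proof}
The flow differs from $V$ only before the later edge of the strip, where there is no shock. For $r\le\tau/4$, $V$ is constant in that region and Lemma \ref{pulse} applies. So $U-V$ is negligible for $\sqrt{\ell_1}/3\le r\le\tau/4$.

For $r\ge\tau/4$ we use $r|V_t|\le C$. With the operators $L_\pm$ of $U$, it gives
\[
|L_-(a-a_V)|+|L_+(b-b_V)|\le C|U-V|.
\]
The interval $[\tau/4,1]$ has logarithmic length at most $C/\delta$. By Gronwall's lemma, $U-V$ stays negligible. For the same reason, corresponding characteristics stay at a negligible distance. The states on them thus have a negligible difference for $r\ge\sqrt{\ell_1}/3$.

A characteristic of either family with $|\zeta+\tau|\ge\sqrt{\ell_1}$ meets the perturbation only for $r\ge\sqrt{\ell_1}/3$. Up to $r=\tau/4$, equation \eqref{ric2} shows that $\Pi$, respectively $\Sigma$, deviates negligibly from its value for $V$. On $[\tau/4,1]$ the same follows from \eqref{ric} and Gronwall's lemma. This proves (ii), and (i) for these labels.

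Now let $|\zeta+\tau|\le\sqrt{\ell_1}$. The incoming characteristic of $V$ stays in the constant region. Hence $\Pi=\eta+O(\delta^{3/2})$ on that of $U$, by Lemma \ref{pulse} and \eqref{ric2}. On the outgoing characteristic, $|Y|\le C\delta^{3/2}$ up to $r=\tau/4$. Afterwards $L_+\Sigma\ge-C\delta^2$, so that $Y\ge-C\delta$. This proves (i), and Proposition \ref{local} gives the continuation.

The width $\Delta$ of the strip is at most $3\sqrt{\ell_1}$ for $r\le\ell_1$. By (i) and $\partial_b\mu_+<0$, it satisfies $r\Delta'\le C\delta\Delta$. This gives (iii).

For (iv), put $Z=\Sigma-\Sigma_V$ on the characteristic with label $-\tau$. At $r=\tau/4$ we have $Z=\beta_1(1+o(1))$. Subtract the equations \eqref{ric}, using $0\le Y_V\le3$ and $Y\le K$. While $Z\ge0$, we obtain
\[
L_+Z\ge(2Y_V-C\delta)Z
\]
up to a negligible term. Lemma \ref{self}(iii) applies to this label, by (A) and by (iii) with $\beta_1=0$. Hence $Z\ge\beta_1\delta^{-2}/C$ at $r=1$.
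\end{proof}

The next lemma shows that incoming waves with $\Pi>0$ can be traced back to infinity.

\begin{lemma}\label{far}
Let a flow be given for $r\le2.4$, with $U=U_*$ for $t+r\le-4$. Assume that on $r=2.4$, $t\le2.3$ it is $C^1$ and satisfies $|U-U_*|+|X|+|Y|\le C\delta$. Assume that on this line $a_t,b_t\ge0$ on the incoming characteristics with labels $\zeta\le-3$, and $\Pi\ge\eta/2$ on the others. Then the flow extends without shocks to $r\ge2.4$, $t\le2.3$, with
\[
|U-U_*|+|X|+|Y|\le\frac{C\delta}{1+\delta\sigma},\qquad\sigma=\log(r/2.4).
\]
\end{lemma}
\begin{proof}
Write $U-U_*=(\hat a,\hat b)$ and $E=M\delta e^{-\sigma/100}$. On $t=2.3$ we prescribe $a$ by
\[
r\hat a_r+\tfrac32\hat a=e(\sigma).
\]
Here $e(0)$ is fixed by compatibility, $e=E/2$ for $\sigma\ge\delta$, and $e$ is affine in between. We choose the constant $M$ so large that $|e(0)|$ and the values of $|\hat a|,|\hat b|$ on $r=2.4$ are at most $M\delta/100$. Then $|e|\le E/2$, and so $|\hat a|<E$ on $t=2.3$.

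\textit{Step 1:} Assume $|\hat a|\le E$ up to radius $r$. Traced back from $(t,r)$, an outgoing characteristic reaches $\{r=2.4\}$ or $\{t+r\le-4\}$ at a radius of at least $r/5$. Since $c\mu_+=1+O(\delta)$, equation \eqref{sys} gives
\[
|\hat b|\le5^{1/100}(0.01+0.8+C\delta)E\le0.85E.
\]
At a point with $|\hat a|=E$ we would have $L_-|\hat a|\le-0.14E<L_-E$. Therefore $|\hat a|\le E$ persists. Integrating \eqref{ric2} along the same outgoing characteristics gives $|Y|\le CE$.

\textit{Step 2:} On $t=2.3$, equation \eqref{sys} yields
\[
\Pi=\kappa(e-\hat b/2)+O(E^2).
\]
For $\sigma\ge\delta$ this gives $\Pi\asymp E$. For $\sigma\le\delta$ we have $e\ge e(0)$, and $\hat b$ varies by $O(\delta^2)$. Hence $\eta/4\le\Pi\le CE$ there.

Let $A$ be a large constant. By \eqref{ric2},
\[
-C(\Pi^2+E^2)\le L_-\Pi\le-\tfrac14\Pi^2+CE^2.
\]
So $A\delta/(1+\delta\sigma)$ is an upper barrier for $\Pi$, and $AE^2$ is a lower barrier. For small $\delta$, the upper bound holds wherever an incoming characteristic enters the region. The lower bound holds at these points too, except for the labels $\zeta\le-3$. For those labels (MO) gives $X\ge0$. In all cases $X\ge-CE$, and the claim follows from Proposition \ref{local}.
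\end{proof}

\begin{theorem}\label{block}
For every sufficiently small $\delta>0$ there is a flow $U^\delta$ on $\{t\le2.3,\ r\ge0\}$ such that:
\begin{enumerate}[label=(\roman*)]
\item $|U^\delta-U_*|\le C\delta$, and $U^\delta=U_*$ for $t+r\le-4$.
\item There is exactly one shock. It starts at $(0,0)$, reaches $t=2.3$ at a radius less than $2.4$, and has strength at most $e^{-1/(C\delta)}$.
\item Near a point $(t_*,0)$ with $0<t_*<2.3$, the gas is at rest with $\kappa\log\rho=-\delta^{4/3}$.
\item $\sup_{t\le2.3}\big(|U^\delta-U_*|+r|U^\delta_t|\big)\to0$ as $r\to\infty$.
\end{enumerate}
\end{theorem}
\begin{proof}
We choose the parameters in \eqref{g}. Lemmas \ref{axis}, \ref{behind} and \ref{first} describe the flow for $r\le1$ and behind the shock.

\textit{Step 1: A priori estimates.} Suppose that the flow exists up to a radius $r\in[1,2.4]$, with
\begin{equation}\label{boot}
Y\le3K,\qquad\int_1^r|Y_0|\,dr\le100.
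\end{equation}
The following bounds close by a continuity argument. Lemma \ref{shock}(i) gives $s\asymp s_*$. By (MP) and \eqref{rh}, $|U-U_*|\le C\delta$. By \eqref{ric2}, $\Sigma$ decreases by at most $C\delta^2$ along outgoing characteristics, so $Y\ge-C\delta$.

An incoming characteristic crosses the shock at most once, and there
\begin{equation}\label{jump}
-Cs_*\le\Pi_0-\Pi_1\le C\delta.
\end{equation}
Apart from this jump, $\Pi$ changes by $O(\delta^2)$ along it. Hence $|X|\le C\delta$. Finally, $Y=\Sigma+O(\delta)$, and \eqref{ric} gives
\begin{equation}\label{inv}
L_+(1/\Sigma)=-1+O(\delta)\qquad\text{where }\Sigma\ge1/2.
\end{equation}

\textit{Step 2: Choice of $\tau$ and $\beta_1$.} Let $\beta_2=0$, and first let $\beta_1=0$. Since $Y\le2+C\delta$ on $r=1$, \eqref{inv} shows that the flow exists up to $r=1.1$ with $Y\le3$. Consider the outgoing characteristic which meets the shock from ahead at $r=1.1$. We define $\tau$ by calling its label $-\tau+\sqrt{\ell_1}$. By \eqref{dW}, $|d'|\le C(s_*+d)$ along it, so (A) holds.

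For any $\beta_1$, the shock is then unchanged up to $r=1.1$, where the strip first touches it. Outside the strip, $Y\le3$ up to this radius, by Lemma \ref{first}(ii) and \eqref{inv}.

Consider the set of $\beta_1\in[0,\delta^{3/2}]$ for which the flow exists up to $r=1.1$ with $\sup Y<K$. It is relatively open and contains $0$. It does not contain $\delta^{3/2}$, by Lemma \ref{first}(iv) and \eqref{inv}. We fix $\beta_1$ as the smallest number outside this set.

By continuous dependence, $Y\le K$ as long as this flow exists. So it exists up to $r=1.1$, and $\max Y=K$. The maximum is attained in the strip. By \eqref{ric2}, some characteristic of the strip, with label $\zeta_*$, has $Y\ge K-1$ at $r=1.1$.

\textit{Step 3: No further shock forms.} This step applies to $\beta_2=0$. It also applies to $\beta_2=2\eta$, provided that the second pulse does not reach the shock before $r=1.1$. We improve \eqref{boot}. By Lemma \ref{shock}(ii),
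\begin{equation}\label{absorb}
d'\le-\tfrac\kappa2W+C\delta(|W|+d),\qquad W\ge s-C\delta d.
\end{equation}

As in Lemma \ref{first}(iii), the strip has width at most $C\ell_1^{1/3}$ at $r=1.1$. On it, \eqref{absorb} gives $d'\le-s_*/C$. So the shock absorbs the whole strip before $r=1.1+\ell_1^{1/4}$. Since $K\ell_1^{1/4}=o(1)$, \eqref{inv} shows that $Y\le2K$ in the strip. Its contribution to the integral in \eqref{boot} is $o(1)$.

Now take an outgoing characteristic ahead of the shock and outside the strip. Let $\bar Y,\bar W,\bar d$ be its values at $r=1$. If $\bar Y\le1.1$, then \eqref{inv} and $1/1.1-\log2.4>0.033$ give $Y\le40$.

If $\bar Y>1.1$, then Lemmas \ref{self}(iv) and \ref{first}(ii) give $\bar W>0$ and
\[
2\bar d\le\kappa\bar W(2/\bar Y-1+C\delta).
\]
By \eqref{dW} and Gronwall's lemma, $|W|+d\le C\bar W$ and $W=\bar W(1/r+O(\delta))$. By \eqref{absorb}, the characteristic is absorbed while $\log r\le2/\bar Y-1+C\delta$. Until then, \eqref{inv} gives
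\[
1/Y\ge1-1/\bar Y-C\delta\ge0.08.
\]
Hence $Y\le40$ outside the strip. This improves \eqref{boot}, and the flow exists up to $r=2.4$.

\textit{Step 4: The steep wave is not too narrow.} Let $\beta_2=0$, and let $r_*\ge1.1$ be the radius at which the characteristic $\zeta_*$ is absorbed. There $Y_0\ge K-2$. We claim that
\begin{equation}\label{window}
Y(t,r_*)\ge K/2\qquad\text{for }0<S(r_*)-t\le\ell_2^{1/4}.
\end{equation}
Trace the characteristic through $(t,r_*)$ and the characteristic $\zeta_*$ back to $r=\ell_1$. Let $\Delta(r)$ be their distance, and let $G(r)$ be the supremum of $1+|X|+|Y|$ between them.

All characteristics between them exist up to $r_*$, and $L_+\Sigma\ge\Sigma^2/3$ where $\Sigma\ge1$. Therefore
\[
G\le C\min\Big(K,\;1+\frac1{\log(r_*/r)}\Big),\qquad\int_{\ell_1}^{r_*}G\,\frac{dr}r\le C\log\frac1{\ell_1}.
\]
Since $|r\Delta'|\le CG\Delta$, we get $\Delta\le\ell_1^{-C}\ell_2^{1/4}$. The states on the two curves differ by at most $CK\Delta/\ell_1$.

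Let $D$ be the difference of $\Sigma$ on the two curves. The rescaled bound on $U_{tt}$ in Lemma \ref{axis} gives $|D|\le C\Delta/\ell_1$ at $r=\ell_1$. By \eqref{ric},
\[
|rD'|\le CG|D|+CK^3\Delta/\ell_1.
\]
Thus $|D(r_*)|\le\ell_1^{-C}\ell_2^{1/4}=o(1)$, which proves \eqref{window}.

\textit{Step 5: Choice of the second pulse.} The incoming characteristic through $(S(r_*),r_*)$ has a label $t_0=2.2+O(\delta)$. We set $t_*=t_0+\ell_2$ and $\beta_2=2\eta$. Then $g=-\eta$ near $t_*$, which gives (iii). For $r\le r_*$, the shock and the flow ahead of it do not change. So Step 3 and \eqref{window} apply to the new flow.

Behind the shock, $|X|+|Y|\le C\delta$. Hence the incoming characteristics with $|\zeta-t_*|\le\ell_2$ stay within a distance $C\ell_2^{1-C\delta}\le\ell_2^{1/2}$ of each other. They cross the shock at radii in $[r_*,r_*+\ell_2^{1/2}]$. The outgoing characteristics absorbed from ahead in this interval pass through the set in \eqref{window}. So $Y_0\ge K/3$ at these crossings.

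For these labels, Lemmas \ref{shock}(i) and \ref{behind} now give
\[
\Pi_0\ge-\eta-o(\eta)+s_*^3K/C=-\eta-o(\eta)+\delta/C\ge\eta.
\]
For all other labels $\zeta\ge-3$, we have $\Pi\ge\eta-o(\eta)$ at $r=1$, by Lemmas \ref{axis}, \ref{behind} and \ref{first}. By Step 1 and \eqref{jump}, we conclude that $\Pi\ge\eta/2$ on $r=2.4$ for every label $\zeta\ge-3$.

For $\zeta\le-3$, (MO) gives $a_t,b_t\ge0$. The half-line $r=2.4$, $t\le2.3$ lies ahead of the shock. Its outgoing characteristics cross $r=1$ at times $t\le0.95$, where $|Y|\le C\delta$. By \eqref{ric2}, this bound persists up to $r=2.4$. Lemma \ref{far} completes the proof.
\end{proof}

\section{The Cauchy problem}\label{s6}
We insert small copies of $U^\delta$ into one another. The following lemma continues the resulting perturbation outwards.

\begin{lemma}\label{stable}
Let $U$ be a flow on $\{t\le t',\ r_1\le r\le r_2\}$ with $r_1>0$, constant for all sufficiently negative $t$, and let $t''<t'$. Consider data on $r=r_1$ which agree with $U$ near its shocks and for sufficiently negative $t$. If their difference from $U$ tends to zero in $C^1$, then they are eventually attained by flows on $\{t\le t'',\ r_1\le r\le r_2\}$ which converge to $U$ in the piecewise $C^1$ sense.
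\end{lemma}
\begin{proof}
The shocks are finitely many curves of bounded slope. So we can split $[r_1,r_2]$ into finitely many intervals $J$ with the following property. For each $J$ there is an interval $I\subset(t'',t')$ such that $I\times J$ contains no shock and no characteristic crosses a third of $I$ within $J$.

At the left end of $J$, use a cut-off in the first third of $I$ to replace the data by those of $U$ at all later times. By Proposition \ref{local}, the solution exists over $J$ and converges to $U$. It equals $U$ from the last third of $I$ onwards, so no boundary condition is needed. Repeat this on the next interval. The cut-offs do not change the data for $t\le t''$, so the pieces form a flow there.
\end{proof}

\begin{theorem}\label{main}
Let $\gamma>1$ and $\varepsilon>0$. There are $T>0$ and a piecewise classical entropy solution of \eqref{euler} on $[0,T]\times\mathbb R^3$ such that:
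\begin{enumerate}[label=(\roman*)]
\item The initial data are $C^1$, equal $(1,0)$ outside $\{1/2\le|x|\le6\}$, and satisfy $\|(\rho-1,\mathbf u)(0,\cdot)\|_{C^1}\le\varepsilon$.
\item $\rho\le1+\varepsilon$ and $|\mathbf u|\le\varepsilon c$ everywhere.
\item For each $T'<T$, the density is bounded away from zero on $[0,T']\times\mathbb R^3$, and this set contains finitely many shocks.
\item The sum over all shocks of the maximal jump of $\log\rho$ is at most $\varepsilon$.
\item $\rho(t,x)\to0$ as $(t,x)\to(T,0)$.
\end{enumerate}
\end{theorem}
\begin{proof}
For a large $N$ and $n\ge0$, put
\[
\delta_n=(n+N)^{-3/4},\qquad\rho_n=\exp\Big(-\frac1\kappa\sum_{j<n}\delta_j^{4/3}\Big),\qquad k_n=\rho_n^\theta.
\]
Then $\rho_n\to0$. On the other hand, $\sup_n\delta_n$ and $\sum_ne^{-1/(C\delta_n)}$ tend to zero as $N\to\infty$.

\textit{Step 1:} We construct flows $U^n$ on $\{t\le t_n',\ r\le5\}$ such that
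\[
U^n=k_nU_*\quad\text{on }[t_n,t_n']\times[0,r_n],\qquad r_n\le k_n(t_n'-t_n)/4.
\]
We start with $U^0=U_*$, $[t_0,t_0']=[0,2]$ and $r_0=1/2$.

Given $U^n$, let $\bar t_n$ be the midpoint of $[t_n,t_n']$, and let $\lambda>0$ be small. For $r\le r_n$ we keep $U^n$ on $t\le t_n$. On $t_n\le t\le\bar t_n+2.3\lambda/k_n$ we use
\[
k_nU^{\delta_n}\big(k_n(t-\bar t_n)/\lambda,\;r/\lambda\big).
\]
By Theorem \ref{block}(i), the two definitions agree near $t=t_n$. The new shock lies in $r<2.4\lambda$.

By Theorem \ref{block}(iv), the change on $r=r_n$ tends to zero in $C^1$ as $\lambda\to0$. We extend it up to $t_n'$, keeping this property, and apply Lemma \ref{stable} on $r_n\le r\le5$. This defines $U^{n+1}$. By Theorem \ref{block}(iii), it equals $k_{n+1}U_*$ on a rectangle of the required form. We may take $[t_{n+1},t_{n+1}']\subset(\bar t_n,t_n')$ and $r_{n+1}\le r_n/2$.

\textit{Step 2:} The intervals $[t_n,t_n']$ shrink to a point $T$. We choose each $\lambda$ so small that $T\le1.1$ and that, on $r\ge r_n$, the piecewise $C^1$ distance between $U^{n+1}$ and $U^n$ is at most $\varepsilon_n$. Here $\varepsilon_n$ is chosen after $U^n$ has been constructed. We make $\sum_{j\ge n}\varepsilon_j$ small compared with $\varepsilon$ times the minima of the density, the sound speed, the shock strengths and the distances between the shocks of $U^n$.

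Then $U^n$ converges in the piecewise $C^1$ sense on every set $\{t\le T,\ r_j\le r\le5\}$. The limit satisfies PC1 and PC2. By finite speed of propagation, it coincides with $U^n$ on the earlier side of the incoming characteristic with label $t_n$. The $(n+1)$-st shock starts at the time $\bar t_n$, and $\bar t_n\to T$. This gives (iii).

The Mach number and the jumps of $\log\rho$ are invariant under \eqref{scale}. So Theorem \ref{block}(i) and (ii) give (ii) and (iv) if $N$ is large. They also give $\rho\le2\rho_n$ on $[t_n,T]\times[0,r_n]$, which proves (v).

\textit{Step 3:} The limit equals $U_*$ for $t=0$ and $r\le1/2$. On $1/2\le r\le5$ it has no shocks and is as close to $U_*$ in $C^1$ as we wish. Extend its values at $t=0$ to $C^1$-small data which equal $U_*$ for $r\ge6$.

These data have a $C^1$-small classical solution on $\{0\le t\le T,\ r\ge1+1.1t\}$. By uniqueness, it agrees with our limit on $\{1+1.1t\le r\le5-1.1t\}$. We join the two along $r=3$ and obtain (i).

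For $x\ne0$, PC1 and PC2 imply \eqref{euler} and \eqref{energy}, because Lax shocks dissipate energy. The solution is bounded. Hence a cut-off at $|x|=\varrho$ produces errors $O(\varrho^2)$ in the weak formulations, and PC0 follows as $\varrho\to0$.
\end{proof}

\section{Conclusion}\label{s7}
For every polytropic exponent, we constructed an entropy solution of the three-dimensional isentropic Euler equations which reaches the vacuum in finite time from $C^1$ data arbitrarily close to rest.\medskip

Two effects of very different size are combined. A weak shock emits a rarefaction whose amplitude is only cubic in the shock strength. Spherical focusing turns this wave into a drop of the density whose size depends only logarithmically on its amplitude. For this reason the shock strengths are summable, while the drops of $\log\rho$ are not.\medskip

The initial data contain waves on arbitrarily small scales, and our proof does not produce $C^\infty$ data. It also depends on three-dimensional focusing, so it does not answer the corresponding question in one or two dimensions.

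\end{document}
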